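\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\o{\omega}
\def\p{\partial}
\def\vp{\varphi}
\def\R{{\bf R}}
\def\cA{{\cal A}}
\def\cD{{\cal D}}
\def\cG{{\cal G}}
\def\cL{{\cal L}}
\def\bv{{\bf v}}
\def\bfe{{\bf e}}
\def\bfm{{\bf m}}

\begin{document}

\begin{center}
{\Large\bf Stability in $C^0$ and finite-time singularities\\[2pt] for the Type IIA flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
{\footnotesize
Ricci-flat K\"ahler structures on compact Calabi-Yau 3-folds are shown to be dynamically stable for the Type IIA flow under perturbations which are small only in $C^0$. Without smallness, convergence fails. On the Fermat quintic there are smooth initial data, isotopic to the Ricci-flat structure through cohomologous Type IIA structures and arbitrarily close to it in $L^{3/2}$, for which the flow becomes singular in finite time. The singularity is modeled on a new asymptotically conical shrinking soliton on $T^*S^3$.}
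\end{abstract}

\section{Introduction}

By a theorem of Cao \cite{Cao}, the K\"ahler-Ricci flow on a compact Calabi-Yau manifold converges to a Ricci-flat metric from every initial K\"ahler metric. The Type IIA flow approaches the same metrics from the symplectic side: the symplectic form is fixed, and the complex structure is the unknown. It was introduced by Fei, Phong, Picard, and Zhang \cite{FPPZ1} to solve the equations of Tseng and Yau \cite{TY2} for the Type IIA string. This paper is concerned with how far from a Calabi-Yau structure the flow can start and still converge, and in particular with whether it has an analogue of Cao's theorem.

\medskip
Let $(M,\o)$ be a compact symplectic 6-manifold. A primitive 3-form $\vp$ is {\it positive} if Hitchin's construction \cite{H} assigns to it an almost-complex structure $J_\vp$ such that $g_\vp=\o(\cdot,J_\vp\cdot)$ is a metric. If $\vp$ is also closed, $(\vp,\o)$ is a {\it Type IIA structure}. The Type IIA flow is
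\be\label{iia}
\p_t\vp=d\Lambda d(|\vp|^2\hat\vp),
\ee
where $\Lambda$ is the contraction with $\o$, and the norm $|\vp|$ and the Hodge dual $\hat\vp$ are taken with respect to $g_\vp$. The flow has a unique smooth solution for a short time \cite[Theorem 2]{FPPZ1}. Its stationary points, the {\it Ricci-flat Type IIA structures}, are those for which $J_\vp$ is integrable and $|\vp|$ is constant.

Two general convergence results are known. The flow converges whenever the initial $J_\vp$ is integrable \cite[Theorem 9]{FPPZ1}. For non-integrable data, the main theorem of \cite{FPPZ2} is the following.

\medskip\noindent
{\bf Theorem A} \cite[Theorem 1]{FPPZ2}. {\it Let $(\bar\vp,\bar\o)$ be a Ricci-flat Type IIA structure on a compact 6-manifold. If a Type IIA structure $(\vp_0,\o_0)$ is sufficiently close to $(\bar\vp,\bar\o)$ in $W^{10,2}$, then its Type IIA flow exists for all $t\geq0$ and converges smoothly to a Ricci-flat Type IIA structure $(\vp_\infty,\o_0)$.}

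\medskip
Our first result removes all derivatives from the hypothesis.

\begin{theorem}\label{C0}
Let $(\bar\vp,\bar\o)$ be a Ricci-flat Type IIA structure on a compact 6-manifold $M$. There is $\epsilon_0>0$ such that, for every smooth Type IIA structure with
$$|\vp_0-\bar\vp|_{C^0}+|\o_0-\bar\o|_{C^0}<\epsilon_0,$$
the flow (\ref{iia}) exists for all $t\geq 0$ and converges smoothly to a Ricci-flat Type IIA structure $(\vp_\infty,\o_0)$.
\end{theorem}

One would like to drop the smallness altogether, at least for data which are isotopic to $\bar\vp$ within its cohomology class. Our main result is that this is impossible, and that the $C^0$ norm cannot even be replaced by the $L^{3/2}$ norm.

\begin{theorem}\label{sing}
There is a constant $\beta\in(\frac12,1)$ with the following property. Let $(\bar\vp,\o)$ be a Type IIA structure on a compact 6-manifold $M$, and let $L\subset M$ be an embedded Lagrangian, diffeomorphic to a spherical space form $S^3/\Gamma$, with $\bar\vp|_L=0$. Then for every neighborhood $U$ of $L$ and every $\epsilon>0$ there is a smooth Type IIA structure $(\vp_0,\o)$ such that:
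\begin{itemize}
\item[\rm(a)] $\vp_0$ is joined to $\bar\vp$ by a path of Type IIA structures on $(M,\o)$, all of which lie in the class $[\bar\vp]$ and equal $\bar\vp$ outside $U$;
\item[\rm(b)] $|\vp_0-\bar\vp|_{L^{3/2}}<\epsilon$;
\item[\rm(c)] the Type IIA flow of $\vp_0$ has maximal existence time $T<\epsilon$, and
$$C^{-1}(T-t)^{\beta-1}\leq\max_M|\vp(t)|^2\leq C(T-t)^{\beta-1}.$$
\end{itemize}
\end{theorem}

\begin{corollary}\label{quintic}
The Fermat quintic carries a Ricci-flat Type IIA structure $(\bar\vp,\o)$ for which the conclusions of Theorem \ref{sing} hold.
\end{corollary}

The singularities are modeled on a shrinking soliton.

\begin{theorem}\label{soliton}
There are $a\in(1,\frac32)$ and an $SO(4)$-invariant solution $\vp_S(t)$, $t<0$, of the Type IIA flow on $T^*S^3$ with its canonical symplectic form, with the following properties. Set $\beta=1/(4-2a)$, and let $\delta_\lambda$ be the dilation of the fibers by $\lambda^{2\beta}$. Then
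\be\label{selfsim}
\delta_\lambda^*\vp_S(\lambda^2t)=\lambda^{2a\beta}\vp_S(t)\qquad(\lambda>0),
\ee
and away from the zero section $\vp_S$ extends smoothly to $t=0$ as a Type IIA structure.
\end{theorem}

Finite-time blow-up of the Type IIA flow was previously known for invariant structures on a solvmanifold \cite[Theorem 11]{FPPZ1}, where $|\vp|$ blows up at every point and the metric remains smooth. Self-similar symplectic half-flat solutions are studied in \cite{R}, and possible singularity models in \cite{Kl}. To the best of our knowledge, no singularity was known on a Calabi-Yau manifold, and no localized singularity on any compact manifold. Theorem \ref{sing} may be compared with the singularities found by Neves \cite{N} for Lagrangian mean curvature flow, and recently in \cite{OAI} for the Calabi flow. We do not know whether singularities also occur on Calabi-Yau 3-folds with no such Lagrangian $L$, for instance on flat tori, nor whether Theorem \ref{C0} fails in $L^p$ for large $p$.

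Several of our methods have precedents. The smoothing estimate behind Theorem \ref{C0} is of the kind obtained by Simon \cite{Si} and Koch and Lamm \cite{KL} for the Ricci flow. In the same way, Li and Li \cite{LL} recently extended to $C^0$ the stability theorem of Lotay and Wei \cite{LW} for the $G_2$ Laplacian flow. The soliton is an analogue of the explicit $G_2$ shrinkers of Haskins and Nordstr\"om \cite{HN}, but here the exponent $a$ is itself an unknown. The idea of implanting an asymptotically conical shrinker in a compact manifold by adjusting finitely many unstable modes is taken from the work of Stolarski \cite{Sto} on the Ricci flow; see also \cite{LZ}.

\medskip
The paper is organized as follows. In \S\ref{gauge} we show that, after a Hamiltonian reparametrization, the flow is induced by an unconstrained parabolic equation for a potential. Theorem \ref{C0} is proved in \S\ref{stab}. In \S\ref{sol} we prove Theorem \ref{soliton} by a two-parameter shooting argument, whose key is the identity (\ref{key}). In \S\ref{lin} we solve the linearized equation on the soliton up to the singular time. Theorem \ref{sing} and Corollary \ref{quintic} are proved in \S\ref{glue}.

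\section{Hamiltonian reparametrizations of the Type IIA flow}\label{gauge}

\subsection{Preliminaries}

We often omit wedge signs. A primitive form $\vp$ is positive exactly when there is a coframe, orthonormal for $g_\vp$, in which
\be\label{normal}
\o=e^{12}+e^{34}+e^{56},\qquad \vp+i\hat\vp=\tfrac12|\vp|\,(e^1+ie^2)(e^3+ie^4)(e^5+ie^6).
\ee
We write $F(\vp)=|\vp|^2\hat\vp$, and normalize $\Lambda$ by $\Lambda\o=3$. Throughout, $\gamma\in(0,1)$ is fixed and $C^{j+\gamma}$ denotes a parabolic H\"older space.

Let $\Pi$ be the projection onto primitive 3-forms along $\o\wedge\Lambda^1$. If $\chi$ is a primitive 3-form, then $\o\wedge d\chi=0$, so $d\chi=\o\wedge\Lambda d\chi$. Hence
$$\cD\chi:=d\Lambda d\chi$$
is exact and primitive. This is the second order operator of \cite{TY1}. Writing an arbitrary 3-form $\chi$ as $\Pi\chi+\o\wedge\mu$, we see that
\be\label{DPi}
d\chi=\o\wedge\zeta\quad\Longrightarrow\quad\cD\Pi\chi=d\zeta .
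\ee
In particular $\cD\Pi d=0$. Moreover, if $\vp$ is closed and primitive, $H$ is a function, and $\iota_X\o=-dH$, then $d(H\vp)=\o\wedge\iota_X\vp$, and so $\cD(H\vp)=d\iota_X\vp$. Consequently, a solution of
\be\label{ham}
\p_t\vp=\cD\big(F(\vp)+H\vp\big),
\ee
with any smooth time-dependent function $H$, becomes a solution of (\ref{iia}) after pulling back by a Hamiltonian isotopy.

\subsection{The linearized operator}

Fix a positive form $\vp$. Decompose a primitive 3-form as $\psi=\psi'+\psi''$, with $\psi'$ of type $(3,0)+(0,3)$ and $\psi''$ of type $(2,1)+(1,2)$. Under the variation $\delta\vp=\psi$ we have $\delta\hat\vp=\star(\psi'-\psi'')$ and $\delta|\vp|^2=2(\psi,\vp)$; see \cite{H} and \cite[\S2.1]{FPPZ2}. Therefore
\be\label{A}
\cA\psi:=F'(\vp)\psi-2(\psi,\hat\vp)\vp=|\vp|^2\star(3\psi'-\psi'').
\ee
Let $I$ act on 2-forms of type $(2,0)$, $(1,1)$, $(0,2)$ by $-i$, $0$, $i$ respectively, and define on primitive 3-forms
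$$\cG\chi=-\Pi d\big(|\vp|^2(d^\star\chi+2I\Lambda d\chi)\big),\qquad \cL=\cA\cD+\cG .$$
Note that $\cD\cG=0$.

\begin{lemma}\label{symbol}
{\rm(a)} The principal part of $\cL$ is the scalar operator $|\vp|^2g_\vp^{ij}\nabla_i\nabla_j$.

{\rm(b)} If $(\vp,\o)$ is Ricci-flat and $|\vp|=1$, then $\Lambda d\cA\psi=-d^\star\psi+2I\Lambda d\psi$ for every primitive $\psi$.
\end{lemma}

\noindent{\it Proof:} In (b) all the algebraic operators are parallel, so both assertions concern symbols. We may assume that $|\vp|=1$ and that the covector is $e^1$. Let $\o'=e^{34}+e^{56}$. A primitive form can be written as
$$\psi=e^1\zeta_1+e^2\zeta_2+(e^{12}-\o')\mu,$$
where the 2-forms $\zeta_j$ and the 1-form $\mu$ involve only $e^3,\dots,e^6$, and $\zeta_j\wedge\o'=0$. Define $\mu'$ by requiring $\mu+i\mu'$ to be of type $(1,0)$. From (\ref{normal}) and (\ref{A}),
\begin{gather*}
\cA\psi=e^1(2I\zeta_1-\zeta_2)+e^2(\zeta_1+2I\zeta_2)+(e^{12}-\o')\mu',\\
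\Lambda(e^1\psi)=\zeta_2-e^1\mu,\qquad \iota_{e_1}\psi=\zeta_1+e^2\mu,\qquad 2I(e^1\mu)=e^2\mu+e^1\mu'.
\end{gather*}
Thus $\Lambda(e^1\cA\psi)=\zeta_1+2I\zeta_2-e^1\mu'=\iota_{e_1}\psi+2I\Lambda(e^1\psi)$, which is (b). The symbol of $\cA\cD$ sends $\psi$ to $\cA(e^1\zeta_2)=e^2\zeta_2+2e^1I\zeta_2$. The symbol of $\cG$ sends it to
$$\Pi\big(e^1\zeta_1-2e^1I\zeta_2+2e^{12}\mu\big)=e^1\zeta_1-2e^1I\zeta_2+(e^{12}-\o')\mu .$$
The sum is $\psi$, which is (a). Q.E.D.

\section{Stability of the Type IIA flow in $C^0$}\label{stab}

{\it Proof of Theorem \ref{C0}.} Multiplying $\vp$ by a constant only rescales time, so we may assume $|\bar\vp|=1$. In this section, norms, $\nabla$, $d^\star$, and the Hodge Laplacian $\Box$ refer to the Ricci-flat metric. Let $\epsilon=|\vp_0-\bar\vp|_{C^0}+|\o_0-\bar\o|_{C^0}$.

We first smooth the symplectic form by the linear heat equation. Set
$$\theta=e^{-t\Box}(\o_0-\bar\o),\qquad \o_t=\bar\o+\theta,\qquad\iota_V\o_t=-d^\star\theta .$$
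Then $|\nabla^j\theta|\leq C_j\epsilon t^{-j/2}$ for $0<t\leq1$. In particular $\o_t$ is symplectic for small $\epsilon$, and $\p_t\o_t=d\iota_V\o_t$. Consider the flow of Type IIA structures $(\vp,\o_t)$ given by
\be\label{rep}
\p_t\vp=\cD_{\o_t}\big(F_{\o_t}(\vp)+H\vp\big)+d\iota_V\vp,\qquad H=-2(\vp,\hat{\bar\vp}),\qquad\vp(0)=\vp_0.
\ee
By \S\ref{gauge}, it differs from the Type IIA flow by diffeomorphisms.

This flow can be started at any time $t_0$ at which the structure is $C^0$-close to $(\bar\vp,\bar\o)$. Indeed, pulling back by the flow of $-V$ reduces (\ref{rep}) to (\ref{ham}) on $(M,\o_{t_0})$, with $H$ a time-dependent linear function of $\vp$. It is then enough to solve
$$\p_t\chi=F(\vp)+H\vp+\cG\chi,\qquad\vp=\vp(t_0)+\cD\chi,\qquad\chi(t_0)=0,$$
where $\cG$ is built from $\vp(t_0)$. The linearization of this equation has symbol close to that of $\cL$. By Lemma \ref{symbol}(a) it is strongly parabolic, so there is a smooth solution for a short time.

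Let $\psi=\vp-\bar\vp$. Extend $F_\o(\vp)+H\vp$ to non-primitive forms by first projecting $\vp$ to its $\o$-primitive part. Since $\bar\vp$ and $\bar\o$ are parallel, the right side of (\ref{rep}) has the form $d(P(\psi,\theta)\nabla\psi+Q(\psi,\theta)\nabla\theta)$, with $P,Q$ smooth and $P(0,0)\nabla\psi=\Lambda d\cA\Pi\psi$. By Lemma \ref{symbol}(b) and $d\psi=0$, this last expression is $-d^\star\psi$ plus a contraction of $\nabla(\psi-\Pi\psi)$. Now $\psi-\Pi\psi$ is a linear function of $\psi\wedge\bar\o=-(\bar\vp+\psi)\wedge\theta$. Hence
\be\label{div}
(\p_t+\Box)\psi=dG,\qquad G=P_1(\psi,\theta)\nabla\psi+Q_1(\psi,\theta)\nabla\theta,\qquad P_1(0,0)=0.
\ee

Let $\|\cdot\|_{j+\gamma,t}$ be the $C^{j+\gamma}$ norm on $M\times[t/2,t]$, with distances measured in units of $\sqrt t$ and time in units of $t$. For $T\leq1$ in the interval of existence, put $N(T)=\sup_{t\leq T}\|\psi\|_{1+\gamma,t}$. While $N$ is small, (\ref{div}) gives $t^{1/2}\|G\|_{\gamma,t}\leq C(\epsilon+N^2)$. By Duhamel's formula and the bound $|de^{-t\Box}G|_{C^0}\leq Ct^{-1/2}|G|_{C^0}$,
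$$|\psi(t)|_{C^0}\leq C\epsilon+C(\epsilon+N^2)\int_0^t\frac{dt'}{\sqrt{t'(t-t')}}\leq C(\epsilon+N^2).$$
The interior Schauder estimate for divergence form systems on $M\times[t/4,t]$ now gives $N\leq C(\epsilon+N^2)$. The function $N(T)$ is continuous, and $N(0^+)\leq C\epsilon$ because $\psi$ is smooth. So $N\leq C'\epsilon$ throughout, if $\epsilon$ is small. The higher Schauder estimates for (\ref{div}) yield $\|\psi\|_{j+\gamma,t}\leq C_j\epsilon$ for all $j$.

It follows that the solution continues to $t=1$, where it is within $C\epsilon$ of $(\bar\vp,\bar\o)$ in $W^{10,2}$. Up to a diffeomorphism, it is the Type IIA flow of $(\vp_0,\o_0)$ at time $1$. Theorem A completes the proof. Q.E.D.

\begin{remark}
{\rm The stability of the K\"ahler property under symplectic deformations, proved for Calabi-Yau 3-folds in \cite[Theorem 2]{FPPZ2} and in all dimensions in \cite{ST}, also holds for $C^0$-small deformations. For this one only needs to apply Moser's theorem to the path $\o_t$, $0\leq t\leq1$, and then those results to $\o_1$.}
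\end{remark}

\section{A shrinking Type IIA soliton}\label{sol}

\subsection{Invariant Type IIA structures}

Write $T^*S^3=\{(x,y)\in\R^4\times\R^4:|x|=1,\ x\cdot y=0\}$, and let $s=|y|$, $n=y/s$. Complete $x,n$ to an oriented orthonormal frame $x,n,e_1,e_2$, and set $\theta^0=n\cdot dx$, $\theta^j=e_j\cdot dx$, $\nu^j=e_j\cdot dn$. Then
$$\o=d(s\theta^0)=ds\,\theta^0+s(\nu^1\theta^1+\nu^2\theta^2).$$
The 2-forms $\bv=\nu^1\nu^2$, $\bfe=\theta^1\theta^2$, $\bfm=\theta^1\nu^2+\nu^1\theta^2$ are $SO(4)$-invariant, have zero wedge product with $d\theta^0$, and satisfy
$$d\bfe=\theta^0\bfm,\qquad d\bv=-\theta^0\bfm,\qquad d\bfm=2\theta^0(\bv-\bfe).$$
For functions $A(s),B(s)$ we consider the closed primitive form
\be\label{AB}
\vp=d(A\bv-B\bfe)=ds\,(A_s\bv-B_s\bfe)-2f\,\theta^0\bfm,\qquad f=\tfrac12(A+B).
\ee
Invariant structures on this manifold were also studied in \cite{PR}. If $A_s,B_s,f>0$, then $\vp$ is the real part of
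$$c\,(\mu_0\,ds+i\mu_0^{-1}\theta^0)(\mu\nu^1+is\mu^{-1}\theta^1)(\mu\nu^2+is\mu^{-1}\theta^2),$$
where $\mu_0^2=\sqrt{A_sB_s}/(2f)$, $\mu^2=s\sqrt{A_s/B_s}$, and $c^2=2f\sqrt{A_sB_s}/s^2$. Comparing with (\ref{normal}), we see that $\vp$ is positive, that $|\vp|=2c$, and that
\be\label{Finv}
F(\vp)=8s^{-2}f\,\big(A_sB_s\,ds\,\bfm+2f\,\theta^0(A_s\bv-B_s\bfe)\big).
\ee

Call the pair $(A,B)$ {\it admissible} if $A/s^3$ and $B/s$ are positive smooth functions of $s^2\geq0$, and $A_s,B_s>0$ for $s>0$. This is a convex condition. The forms $2s\bfe=\det(x,y,dx,dx)$ and $2s^3\bv=\det(x,y,dy,dy)$ are smooth, so for an admissible pair $\vp$ is smooth across the zero section. There it equals $3A_0\,dy^{123}-B_0(dy^1dx^{23}+dy^2dx^{31}+dy^3dx^{12})$ in an orthonormal frame, with $A_0,B_0>0$. This form is positive, and its pull-back to the zero section vanishes.

Applying $\Lambda d$ to (\ref{Finv}), we find that (\ref{AB}) solves the Type IIA flow if
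\be\label{pde}
\p_tA=16\big[(s^{-2}f^2A_s)_s-s^{-2}fA_sB_s\big],\qquad
\p_tB=16\big[(s^{-2}f^2B_s)_s-s^{-2}fA_sB_s\big].
\ee

\subsection{The soliton equations}

We look for solutions of (\ref{pde}) of the form $|t|^{a\beta}(A,B)(|t|^{-\beta}s)$, $t<0$, with $\beta=1/(4-2a)$. Put $\sigma=\log s$, $D=d/d\sigma$, and
$$p=\frac{DA}A,\qquad q=\frac{DB}B,\qquad k=\frac{A-B}{A+B},\qquad Z=\frac{\beta s^4}{16f^2}.$$
Then (\ref{pde}) becomes the autonomous system
\be\label{ode}
\begin{aligned}
Dp&=3p-(2+k)p^2+Z(p-a),&\qquad Dk&=w\,(p-q),\\
Dq&=3q-(2-k)q^2+Z(q-a),&\qquad DZ&=GZ,
\end{aligned}
\ee
where $w=\frac12(1-k^2)$ and $G=4-(1+k)p-(1-k)q$. Conversely, a solution with $Z>0$ determines $f$, and then $A=(1+k)f$ and $B=(1-k)f$.

In the unknowns $p,q,(1+k)/s^2,Z/s^2$, the system has a regular singular point at $s=0$. Its linearization at the values $(3,1,1,b)$ has eigenvalues $-3,-3,0,0$. So for each $(a,b)$ there is a unique solution, analytic in $(s^2,a,b)$ near $s=0$, such that
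\be\label{series}
1+k=s^2,\quad Z=bs^2,\quad p=3+\frac{b(3-a)-9}5s^2,\quad q=1+\frac{1-b(a-1)}5s^2
\ee
modulo $O(s^4)$. If $b>0$, the pair $(A,B)$ is admissible as long as $p,q>0$. We shall find parameters with
$$1\leq a\leq\tfrac32,\qquad 0<b\leq b_1(a):=\frac4{3-a}$$
for which the solution remains for all $s>0$ in the region
$$W=\{a<p<2-k,\quad 0<q<a\}.$$

Set $\Phi=p+k-2$ and $E=Z(p-a)-w(p+q)$. Then
\be\label{key}
\begin{aligned}
D\Phi&=-(2+k)p\,\Phi+E,\\
DE&=(G-w)E+(Z-w)D\Phi-w(p+q)\Phi+w\,(2+k-q)\big(p-(1-k)q\big).
\end{aligned}
\ee
To check the second identity, differentiate $E$ and substitute $Dp=D\Phi-w(p-q)$, $Z(q-a)=E+w(p+q)-Z(p-q)$, and $G+k(p-q)=4-p-q=2+k-q-\Phi$. We shall also use $\Sigma=q^{-1}+p^{-1}$ and $\Theta=q^{-1}-p^{-1}$, which satisfy
\be\label{ST}
D\Theta=-2k+\big(Z(a\Sigma-1)-3\big)\Theta,\qquad
D\Sigma=4-3\Sigma+Z\big(\tfrac a2(\Sigma^2+\Theta^2)-\Sigma\big).
\ee

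\subsection{Exit from the region $W$}

Let $s_*\in[0,\infty]$ be the largest number such that the solution lies in $W$ on $(0,s_*)$. In $W$ the function $k$ increases, $-1<k<2-a$, and $G$ is bounded, so the solution cannot blow up there. By (\ref{series}), the function
$$u=-\Phi/(1+k)$$
is analytic at $s=0$, with $u(0)=(4-b(3-a))/5$. Hence $s_*>0$ when $a>1$ and $b<b_1(a)$.

\begin{lemma}\label{exit}
Suppose that $s_*<\infty$. Then the solution is outside $\overline W$ for $s$ slightly larger than $s_*$, and the equalities $p=a$ and $u=0$ do not both hold at $s_*$. If $a=1$ or $b=b_1(a)$, then $s_*=0$.
\end{lemma}

\noindent{\it Proof:} By (\ref{series}), $2+k-q=c_1s^2+O(s^4)$ with $c_1>0$. If $a=1$, then $q>a$ for small $s$. If $b=b_1(a)$, then $\Phi=\Phi_2s^4+O(s^6)$. In that case (\ref{key}) gives first $E=7\Phi_2s^4+O(s^6)$, and then $28\Phi_2=14\Phi_2+c_1$, so $\Phi>0$ for small $s$. Since $p(0)=3\neq a$, the lemma holds in these two cases.

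Now let $0<s_*<\infty$. We have $q<2+k$ on $(0,s_*]$, because at a first point of equality we would have
$$D(q-k)=-2wq+Z(q-a)-w(p-q)<0.$$
If $p=a$ and $\Phi=0$ at $s_*$, then $D\Phi=E<0$, which contradicts $\Phi<0$ before $s_*$. It remains to find a face of $W$ which is crossed transversally at $s_*$. We use the fact that a function reaching $0$ from below cannot have zero first derivative and positive second derivative.
\begin{itemize}
\item If $q=0$, then $Dq=-aZ<0$.
\item If $q=a<p$ and $Dq=0$, then $D^2q=a^2Dk>0$, which is impossible.
\item If $p=a>q$ and $Dp=0$, then $D^2p=-a^2Dk<0$, which is impossible.
\item If $p=q=a$, then $Dp\leq0\leq Dq$ and $Dp+Dq=6a-4a^2\geq0$. So $Dq=0$ would force $a=\frac32$ and $k=0$. But for $a=\frac32$ the line $\{p=q=\frac32,\ k=0\}$ is invariant, and our solution does not lie on it.
\item If $\Phi=D\Phi=0$, then $E=0$, and (\ref{key}) gives
$$D^2\Phi=w\,(2+k-q)\big(1-(1-k)(q-1)\big)>0,$$
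because $q\leq\frac32$ and $0<1-k<2$. This is again impossible. \hfill Q.E.D.
\end{itemize}

\begin{lemma}\label{right}
If $a=\frac32$, then $s_*<\infty$ implies $q(s_*)<a$. Moreover, if $a=\frac32$ and $s_*=\infty$, it is impossible that $Z\to\infty$ and $p,q\to a$.
\end{lemma}

\noindent{\it Proof:} For $a=\frac32$, (\ref{series}) gives $\Sigma-\frac43=bs^2/15+O(s^4)$, and (\ref{ST}) reads
$$D(\Sigma-\tfrac43)=(\tfrac34Z\Sigma-3)(\Sigma-\tfrac43)+\tfrac34Z\Theta^2 .$$
So $\Sigma>\frac43$ for $s>0$ as long as $p,q>0$, and this is incompatible with $p\geq q=\frac32$. If $Z\to\infty$, then $\Sigma$ is eventually increasing, so it cannot tend to $\frac43$. Q.E.D.

\begin{lemma}\label{bottom}
There is $b_0\in(0,2)$ such that, for $b=b_0$ and all $a\in[1,\frac32]$, $s_*<\infty$ implies $u(s_*)>0$.
\end{lemma}

\noindent{\it Proof:} For $b=0$ we have $Z\equiv0$, and $(p,q,k)$ does not depend on $a$. Up to a rescaling of $s$, it comes from the stationary solution
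$$A=\sinh z-z,\qquad B=\sinh z+z,\qquad s^2ds=\sinh^2z\,dz$$
of (\ref{pde}), which is Stenzel's metric \cite{Ste}. Along it $(p,q,k)\to(\frac32,\frac32,0)$. Also $E<0$, so $u>0$ for all $s\geq0$ by (\ref{key}).

Suppose the lemma fails. Then there are parameters $(a_n,b_n)\to(a,0)$ for which the exit occurs with $u=0$. By continuous dependence, their exit times tend to infinity. If $a<\frac32$, the Stenzel solution eventually has $q>a$, so the exit times are bounded. Hence $a=\frac32$.

Let $Y=(p-\frac32,q-\frac32,k)$. There are $\sigma_n\to\infty$ such that $u_n>0$ up to $\sigma_n$, while $Y_n(\sigma_n)\to0$ and $Z_n(\sigma_n)\to0$. The linearization of the equations for $Y$ at $Y=0$, $Z=0$ has eigenvalues $-3,-\frac32,-\frac32$. So, in a suitable norm and for small $Y$,
$$D|Y_n|\leq-|Y_n|+CZ_n\big(|Y_n|+|a_n-\tfrac32|\big),\qquad D\log Z_n=1+O(|Y_n|).$$
Thus $Y_n\to0$ uniformly from $\sigma_n$ until $Z_n$ reaches a fixed small value. After translating $\sigma$, the solutions therefore converge locally uniformly on $\R$ to $Y=0$, $Z=e^\sigma$. On this limit $u=\frac12$, so the translated exit times still tend to $+\infty$. In particular $\Theta_n>0$ on any given compact interval, for large $n$.

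The pair $(k_n,\Theta_n)$ solves the linear system formed by $Dk=wpq\,\Theta$ and the first equation of (\ref{ST}). Normalize it to have length one at $\sigma=0$, and pass to a limit. We obtain a nonzero solution on $\R$ of
$$Dk=\tfrac98\Theta,\qquad D\Theta=-2k+(Z-3)\Theta,\qquad Z=e^\sigma,$$
with $\Theta\geq0$. The function $g=e^{3\sigma/2}\Theta$ satisfies $D(e^{-Z}Dg)=-\frac12Ze^{-Z}g$. It is therefore a nonnegative concave function of the variable $\int_0^\sigma e^Zd\sigma$, which ranges over all of $\R$. So $g$ is constant, and then the equations give $g=0$ and $k=0$. This is a contradiction. Q.E.D.

\subsection{Existence of the soliton}

{\it Proof of Theorem \ref{soliton}.} Suppose that $s_*<\infty$ on the whole rectangle $1\leq a\leq\frac32$, $b_0\leq b\leq b_1(a)$. By Lemma \ref{exit}, $s_*$ is upper semicontinuous. It is lower semicontinuous by (\ref{series}) and continuous dependence. Hence $u_1=a-q(s_*)$ and $u_2=u(s_*)$ are continuous on the rectangle. By Lemmas \ref{exit}--\ref{bottom},
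$$u_1=0\ \text{ for }a=1,\quad u_1>0\ \text{ for }a=\tfrac32,\quad u_2=0\ \text{ for }b=b_1(a),\quad u_2>0\ \text{ for }b=b_0 .$$
For each small $\delta>0$, the Poincar\'e-Miranda theorem gives parameters at which $u_1=u_2=\delta$. For these the exit must be through $p=a$. Letting $\delta\to0$, we obtain parameters with $p(s_*)=a$ and $u(s_*)=0$, contrary to Lemma \ref{exit}.

So there are parameters, necessarily with $a>1$, for which $s_*=\infty$. The corresponding pair $(A,B)$ is admissible, and defines a solution $\vp_S$ satisfying (\ref{selfsim}).

It remains to study $s\to\infty$. Since $k$ increases to a limit smaller than $1$, the equation for $k$ shows that $\int^\infty(p-q)\,d\sigma<\infty$. Thus the positive functions $p-a$ and $a-q$ are integrable at infinity, and
$$A/s^a\to c_A>0,\qquad B/s^a\to c_B>0,\qquad Z\to\infty .$$
Next, all the derivatives $D^jp$, $D^jq$ are bounded at infinity. Indeed, if this holds up to order $j-1$, then differentiating (\ref{ode}) gives $D(D^jp)=(Z+O(1))D^jp+O(Z)$. If $|D^jp|$ exceeded a large constant at a large $\sigma$, it would increase from then on, and $D^{j-1}p$ would be unbounded. The same argument applies to $q$. In particular $p-a$ and $q-a$ are $O(1/Z)$, and Lemma \ref{right} shows that $a<\frac32$.

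On compact subsets of $\{s>0\}$, the functions $|t|^{a\beta}(A,B)(|t|^{-\beta}s)$ therefore converge to $(c_As^a,c_Bs^a)$ as $t\to0$, with all $s$-derivatives bounded. By (\ref{pde}) their time derivatives of all orders are bounded as well. The limit has positive $s$-derivatives, so it defines a Type IIA structure $\vp_S(0)$. Q.E.D.

\section{The linearized flow on the soliton}\label{lin}

The soliton descends to $T^*L$ for $L=S^3/\Gamma$, $\Gamma\subset SO(4)$. Set
$$r=s^{1/(2\beta)},\qquad\rho=(r^2+|t|)^{1/2},\qquad h=|\vp_S|^{-2}g_{\vp_S}.$$
The map $(z,t)\mapsto(\delta_\lambda z,\lambda^2t)$ multiplies $r$ and $\rho$ by $\lambda$, the metric $h$ by $\lambda^2$, and $|\vp_S|$ by $\lambda^{\beta-1}$. By Theorem \ref{soliton}, everything is smooth near the compact set $\{\rho=1,\ t\leq0\}$. It follows that the geometry of $h$ is uniformly controlled at the scale $\rho$, that each $h(t)$ is complete with bounded geometry, and that
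\be\label{size}
C^{-1}\rho^{\beta-1}\leq|\vp_S|\leq C\rho^{\beta-1}.
\ee

Let $P=\p_t-\cL$, with $\cL$ built from $\vp_S$, and measure tensors with $h$. Let $\nabla$ be the Levi-Civita connection of $h$, projected to primitive forms. By Lemma \ref{symbol}(a) and scaling,
\be\label{coef}
\cL=\Delta_h+O(\rho^{-1})*\nabla+O(\rho^{-2}),\qquad|\p_th|\leq C\rho^{-2},
\ee
with the corresponding bounds on derivatives. The rescaling $\chi\mapsto\lambda^{-3}\delta_\lambda^*\chi(\lambda^2t)$ preserves pointwise norms and commutes with $P$ up to the factor $\lambda^2$. Let $\|\chi\|_{j+\gamma,\kappa}$ be the supremum of $\rho^{-\kappa}$ times the scale-invariant $C^{j+\gamma}$ norm of $\chi$ on a parabolic cylinder of size $c\rho$, intersected with the domain under consideration. Here $c$ is a small fixed constant.

\begin{proposition}\label{model}
There are $\kappa>2$ and $C$ such that, for every $\tau\in(0,\frac14]$, there is a linear operator $R_0$ with the following property. If $f$ is a primitive 3-form on $T^*L\times[-\tau,0)$ supported in $\{r\leq1\}$, with $\|f\|_{\gamma,\kappa-2}<\infty$, then $\chi=R_0f$ solves $P\chi=f$, the form $\chi(-\tau)$ is smooth, and on $\{r\leq1\}$
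$$\|\chi\|_{2+\gamma,\kappa}\leq C\|f\|_{\gamma,\kappa-2}.$$
\end{proposition}

\noindent{\it Proof:} We may assume $\|f\|_{\gamma,\kappa-2}=1$. Extend $f$ by zero to $-1\leq t<-\tau$. We shall solve $P\chi=f$ on $[-1,0)$ with well-chosen data at $t=-1$.

Let $Y$ be the Banach space of continuous primitive 3-forms with finite norm $\sup e^{-r}|\chi|_{h(-1)}$. Since the geometry is bounded, the Cauchy problem on $[-1,-\frac14]$ is well posed for this weight:
\be\label{cauchy}
|\chi|\leq Ce^r\big(\|\chi(-1)\|_Y+\sup e^{-r}|P\chi|\big).
\ee
Define $S:Y\to Y$ by solving $P\chi=0$ up to $t=-\frac14$ and then rescaling with $\lambda=\frac12$. Then $|S\chi|\leq Ce^{r/2}\|\chi\|_Y$. Together with interior estimates, this gain shows that $S$ is compact.

Choose $\kappa>2$ so that $S$ has no eigenvalue of modulus $2^{-\kappa}$. Then there is an invariant splitting $Y=Y_+\oplus Y_-$, with $Y_+$ finite dimensional, and a number $\vartheta<1$, such that
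$$\|S^n|_{Y_-}\|\leq C(2^{-\kappa}\vartheta)^n,\qquad\|S^{-n}|_{Y_+}\|\leq C(2^{\kappa}\vartheta)^n\qquad(n\geq0).$$
Given $\chi(-1)=\chi_0$, let $\chi_n$ be $\chi(-4^{-n})$ rescaled with $\lambda=2^{-n}$. Then $\chi_{n+1}=S\chi_n+f_n$, where $f_n$ depends linearly on $f$ and $\|f_n\|_Y\leq C2^{-\kappa n}$ by (\ref{cauchy}). We choose $\chi_0=-\sum_{j\geq0}S^{-j-1}f_j^+$, where $f_j^\pm$ are the components in $Y_\pm$. Then
$$\chi_n=\sum_{j<n}S^{n-1-j}f_j^--\sum_{j\geq n}S^{n-1-j}f_j^+,\qquad\|\chi_n\|_Y\leq C2^{-\kappa n}.$$
Using (\ref{cauchy}) again, we get for every $N\geq1$
\be\label{inner}
|\chi|\leq C_N|t|^{\kappa/2}\quad\text{on }\{r^2\leq N|t|\}.
\ee

On the complementary region $\Omega=\{r^2\geq N|t|,\ t\geq-1\}$ we use a barrier. By (\ref{coef}) and the Cauchy-Schwarz inequality,
$$(\p_t-\Delta_h-C_0r^{-2})|\chi|^2\leq r^2|f|^2\leq Cr^{2\kappa-2}.$$
Let $v=r^{2\kappa}\exp\big(2r+Nt(1+r^{-2})\big)$. On $\Omega$ we have $\p_tv=N(1+r^{-2})v$ and $|\Delta_hv|\leq C_1(1+r^{-2})v$, where $C_0,C_1$ do not depend on $N$. Fix $N=C_0+C_1+1$. Then
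$$(\p_t-\Delta_h-C_0r^{-2})v\geq r^{-2}v,$$
and $v$ is comparable to $r^{2\kappa}e^{2r}$ on $\Omega$. We have $|\chi|^2\leq Cv$ on the parabolic boundary of $\Omega$, by (\ref{inner}) and the bound on $\chi_0$. On each time interval $[-1,t']$ with $t'<0$, the coefficients are bounded and $\chi$ grows at most exponentially, so the maximum principle gives $|\chi|^2\leq Cv$ on $\Omega$.

Thus $|\chi|\leq C\rho^\kappa$ on $\{r\leq2\}\times[-1,0)$. Since $P\chi=0$ for $t<-\tau$, interior estimates show that $\chi(-\tau)$ is smooth, with scale-invariant bounds on its derivatives. The Schauder estimates at scale $\rho$, up to the initial time $-\tau$, complete the proof. Q.E.D.

\section{Finite-time singularities on compact manifolds}\label{glue}

Let $L\cong S^3/\Gamma$ be a Lagrangian in a compact symplectic 6-manifold $(M,\o)$. By Weinstein's theorem, we identify a neighborhood of $L$ with a neighborhood of the zero section of $T^*L$.

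\subsection{Gluing in the soliton}

Let $\vp_*$ be a Type IIA structure on $(M\setminus L,\o)$ which equals $\vp_S(0)$ on $\{0<r\leq r_0\}$, for some $r_0\leq1$. Extend $r$ by the constant $r_0$ to the rest of $M$. Choose cut-off functions $\eta_0,\eta_1,\eta_2,\eta$ of $s$, supported in $\{r<r_0\}$ and equal to $1$ near $L$, each equal to $1$ near the support of the preceding one. For $-\tau\leq t<0$ define
\be\label{approx}
\tilde\vp=\vp_*+\cD\Big(-\eta\int_t^0F(\vp_S(t'))\,dt'+(1-\eta)(t+\tau)F(\vp_*)\Big).
\ee
Where $\eta\equiv1$ we have $\tilde\vp=\vp_S$, so $\tilde\vp$ extends smoothly across $L$. Elsewhere $\tilde\vp=\vp_*+O(\tau)$. Hence $\tilde\vp(t)$ is a Type IIA structure on $M$ if $\tau$ is small, and
$$\p_t\tilde\vp=\cD\tilde F,\qquad\tilde F=\eta F(\vp_S)+(1-\eta)F(\vp_*).$$

\begin{proposition}\label{gluing}
For small $\tau$ there is a smooth solution $\vp=\tilde\vp+\cD\chi$ of (\ref{ham}) on $M\times[-\tau,0)$, for a suitable $H$, such that $\chi(-\tau)$ is supported in $\{r<r_0\}$ and
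\be\label{close}
|\vp-\tilde\vp|_{g_{\tilde\vp}}\leq C\tau^{1-\gamma/2}\rho^{\kappa-2}|\tilde\vp| .
\ee
\end{proposition}

\noindent{\it Proof:} Build $\cL$, $\cG$, $P$, $h$, and the weighted norms from $\tilde\vp$. Away from $L$, these norms are equivalent to ordinary H\"older norms, uniformly in $\tau$. We take $H=-2(\cD\chi,\hat{\tilde\vp})$, with the inner product of $g_{\tilde\vp}$, and solve
\be\label{pot}
\p_t\chi=F(\vp)+H\vp-\tilde F+\cG\chi,\qquad\vp=\tilde\vp+\cD\chi .
\ee
Since $\cD\cG=0$, this implies (\ref{ham}). By (\ref{A}), equation (\ref{pot}) is $P\chi=e+N(\cD\chi)$, where
$$e=F(\tilde\vp)-\tilde F,\qquad N(\psi)=F(\tilde\vp+\psi)-F(\tilde\vp)-F'(\tilde\vp)\psi-2(\psi,\hat{\tilde\vp})\psi .$$
The error $e$ vanishes on a fixed neighborhood of $L$. Elsewhere it is smooth in $(z,t,\tau)$ and vanishes at $t=\tau=0$. So $\|e\|_{\gamma,\kappa-2}\leq C\tau^{1-\gamma/2}$.

Next we construct a right inverse of $P$. Given $f$, let $\chi_1=\eta_2R_0(\eta_1f)$. Then $f_1=f-P\chi_1$ vanishes near the support of $\eta_0$. Choose an operator $\cL'$ on $M$, with scalar principal part and with coefficients which are smooth and elliptic uniformly in $\tau$, that equals $\cL$ near the support of $1-\eta_0$. Solve $(\p_t-\cL')v=f_1$ with $v(-\tau)=0$, and put $R'f=\chi_1+(1-\eta_0)v$. By Proposition \ref{model} and the Schauder estimates,
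$$\|R'f\|_{2+\gamma,\kappa}+\|v\|_{C^{2+\gamma}}\leq C\|f\|_{\gamma,\kappa-2},\qquad PR'f=f-[P,\eta_0]v .$$
The commutator has order one and is supported away from $L$. Since $v(-\tau)=0$, we have $\|v\|_{C^{1+\gamma}}\leq C\tau^{1/2}\|v\|_{C^{2+\gamma}}$. So for small $\tau$ the operator $R=R'(PR')^{-1}$ is a right inverse of $P$, bounded uniformly in $\tau$. Every form in its image is, at $t=-\tau$, smooth and supported in $\{r<r_0\}$.

For a 3-form, $|\cdot|_h=|\tilde\vp|^3|\cdot|_{g_{\tilde\vp}}$. Also $|\tilde\vp|$ is bounded below, by (\ref{size}) and $\beta<1$. Hence
\be\label{rel}
|\tilde\vp|^2|\cD\chi|_h\leq C\rho^{\kappa-2}\|\chi\|_{2+\gamma,\kappa},\qquad
\frac{|\cD\chi|_{g_{\tilde\vp}}}{|\tilde\vp|}\leq C\rho^{\kappa-2}\|\chi\|_{2+\gamma,\kappa}.
\ee
The function $F$ is homogeneous of degree three and equivariant under the symplectic group. So for $|\psi|_{g_{\tilde\vp}}/|\tilde\vp|$ small, $|N(\psi)|_h$ is at most $C|\tilde\vp|^2|\psi|_h$ times this ratio. The same holds for differences and for H\"older seminorms. As $\kappa>2$, we obtain for small $\chi,\chi'$
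$$\|N(\cD\chi)-N(\cD\chi')\|_{\gamma,\kappa-2}\leq C\big(\|\chi\|_{2+\gamma,\kappa}+\|\chi'\|_{2+\gamma,\kappa}\big)\|\chi-\chi'\|_{2+\gamma,\kappa}.$$
For small $\tau$, the map $f\mapsto e+N(\cD Rf)$ is therefore a contraction of the ball of radius $2\|e\|_{\gamma,\kappa-2}$. If $f$ is its fixed point, then $\chi=Rf$ solves (\ref{pot}), and (\ref{close}) follows from (\ref{rel}). Finally, (\ref{pot}) is strongly parabolic along the $C^{2+\gamma}$ solution $\chi$, and the initial value is smooth. So $\chi$ is smooth on $M\times[-\tau,0)$. Q.E.D.

\subsection{Construction of the initial data}

{\it Proof of Theorem \ref{sing}.} Let $\vp_1$ be the form (\ref{AB}) of the admissible pair $(s^3,s)$. Both $\bar\vp$ and $\vp_1$ vanish on the Lagrangian $L$, so their Hodge duals restrict to volume forms on $L$. The flow is invariant under $\vp\mapsto-\vp$, so we may assume that these volume forms define the same orientation.

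\medskip\noindent
{\it Step 1: deforming $\bar\vp$ to $\vp_1$ near $L$.} The argument is an instance of Gromov's local flexibility lemma; compare \cite{BH}. Let $K$ be the homotopy operator of the fiberwise retraction onto $L$, which raises the order of vanishing along $L$ by one. Suppose $\psi$ is closed and primitive near $L$, and $\psi|_L=0$. Then $\psi=dK\psi$, and $\o\wedge K\psi$ is closed and $O(s)$. By (\ref{DPi}),
\be\label{poinc}
\psi=\cD\chi,\qquad\chi=\Pi K(\o\wedge K\psi)=O(s^2).
\ee
In particular $\vp_1-\bar\vp=\cD\chi_1$ near $L$, with $\chi_1=O(s^2)$.

Let ${\cal E}\to L$ be the bundle of primitive 3-forms at points of $L$ which vanish on $TL$. For $\chi=O(s^2)$, the value of $\cD\chi$ at a point of $L$ lies in $\cal E$, and is a linear function of the fiber Hessian of $\chi$ at that point. This bundle map is onto, as one sees by applying (\ref{poinc}) to forms with constant coefficients in canonical coordinates. The positive elements of a fiber of $\cal E$ which induce the given orientation are parametrized by $J_\vp$ and $|\vp|$, so they form a contractible set. We can therefore join $\bar\vp$ to $\vp_1$ along $L$ by a smooth path of positive sections of $\cal E$. Adding to $u\chi_1$ suitable forms quadratic in the fibers, we obtain a smooth family $\chi_u=O(s^2)$, $0\leq u\leq1$, from $0$ to $\chi_1$, such that $\bar\vp+\cD\chi_u$ is positive along $L$.

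Given small $s_1,\delta>0$, choose a function $w(s)\in[0,1]$ which is $1$ near $s=0$, is $0$ for $s\geq s_1$, and satisfies $|sw'|+|s^2w''|\leq\delta$. A slowly varying function of $\log s$ will do. Since $\p_u^j\chi_u=O(s^2)$, the derivatives falling on $w$ in
$$\bar\vp+\cD\big(\chi_{vw(s)}\big),\qquad0\leq v\leq1,$$
contribute only $O(\delta)$. So these forms are positive if $s_1$ and $\delta$ are small. They join $\bar\vp$ to a Type IIA structure $\vp_2$ which equals $\vp_1$ on $\{s\leq2s_2\}$ for some $s_2>0$, equals $\bar\vp$ outside $\{s<s_1\}$, and is bounded independently of $s_1$. We take $s_1\leq 1$ so small that $\{s\leq s_1\}\subset U$.

\medskip\noindent
{\it Step 2: inserting the cone.} Choose functions $(A_*,B_*)$ which equal $(c_As^a,c_Bs^a)$ near $s=0$ and $(s^3,s)$ for $s\geq s_2$, and which satisfy
$$0<\p_sA_*\leq Cs^{a-1},\qquad0<\p_sB_*\leq C\qquad(0<s\leq s_2)$$
with $C$ independent of $s_2$. This is possible because $1<a<3$. Replacing $\vp_2$ on $\{0<s\leq s_2\}$ by the form (\ref{AB}) of this pair gives a Type IIA structure $\vp_*$ on $M\setminus L$ which equals $\vp_S(0)$ near $L$. We apply Proposition \ref{gluing}, with $\{r\leq r_0\}\subset\{s<s_2\}$, and set $\vp_0=\vp(-\tau)$.

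\medskip\noindent
{\it Step 3: proof of (a).} The form $\tilde\vp(-\tau)$ equals $\vp_2$ outside $\{s<s_2\}$. By (\ref{Finv}) and (\ref{approx}), on $\{s\leq2s_2\}$ it is the form (\ref{AB}) of a pair which equals that of the soliton near $L$, is $C^1$-close to $(A_*,B_*)$ elsewhere, and equals $(s^3,s)$ for $s\geq s_2$. This pair is admissible. By convexity, the segment from $\vp_2$ to $\tilde\vp(-\tau)$ consists of Type IIA structures. By (\ref{close}), so does the segment from $\tilde\vp(-\tau)$ to $\vp_0$. Along these two segments and the path of Step 1, the form changes by differentials of forms supported in $U$.

\medskip\noindent
{\it Step 4: proof of (b).} Use the metric $\bar g$ of $\bar\vp$. On $\{s\leq s_2\}$, formula (\ref{AB}) gives
$$|\vp_*|_{\bar g}\leq C\big(s^{-2}\p_sA_*+\p_sB_*+s^{-1}(A_*+B_*)\big)\leq Cs^{a-3}.$$
Since $a>1$ and $L$ has codimension three, $s^{a-3}$ is in $L^{3/2}$. Hence $|\vp_*-\bar\vp|_{L^{3/2}}<\epsilon/2$ if $s_1$ is small. As $\tau\to0$, the form $\vp_0$ tends to $\vp_*$ pointwise on $M\setminus L$, and is bounded away from $L$. Near $L$, its norm in the metric of $\vp_S$ is at most $2|\vp_S|$. For $\lambda\leq1$ the map $\delta_\lambda^{-1}$ stretches lengths by at most $C\lambda^{-2\beta}$, so (\ref{selfsim}) gives $|\vp_0|_{\bar g}\leq C\rho^{2\beta(a-3)}\leq Cs^{a-3}$, uniformly in $\tau$. By dominated convergence, (b) holds for small $\tau$.

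\medskip\noindent
{\it Step 5: proof of (c).} By \S\ref{gauge} and uniqueness, the Type IIA flow of $\vp_0$ at time $t\in[0,\tau)$ is the pull-back of $\vp(t-\tau)$ by a symplectomorphism. By (\ref{size}) and (\ref{close}), the maximum of its squared norm is comparable to $(\tau-t)^{\beta-1}$. Since $1<a<\frac32$, we have $\frac12<\beta<1$. Hence the maximal existence time is $T=\tau$, which we may take smaller than $\epsilon$. Q.E.D.

\subsection{Application to Calabi-Yau 3-folds}

{\it Proof of Corollary \ref{quintic}.} Let $M=\{z_0^5+\dots+z_4^5=0\}\subset{\bf CP}^4$, let $\o$ be the Ricci-flat K\"ahler form in the hyperplane class, and let $c$ be complex conjugation. By uniqueness of Ricci-flat metrics, $c^*\o=-\o$, so the real locus $L$ is Lagrangian. The map $x_j\mapsto x_j^5$ is a homeomorphism from $L$ to a real hyperplane. Since $\dim L=3$, it follows that $L$ is diffeomorphic to ${\bf RP}^3=S^3/\{\pm1\}$. Normalize the holomorphic volume form by $c^*\Omega=-\bar\Omega$. Then $\bar\vp={\rm Re}\,\Omega$ defines a Ricci-flat Type IIA structure with $\bar\vp|_L=0$, and Theorem \ref{sing} applies. Q.E.D.

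\begin{remark}
{\rm After a constant rotation of $\Omega$, Theorem \ref{sing} applies to every Calabi-Yau 3-fold containing a special Lagrangian sphere. By Hein and Sun \cite{HS}, such spheres occur as vanishing cycles in smoothings of nodal projective Calabi-Yau 3-folds.}
\end{remark}

\end{document}
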